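\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,microtype}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\an}{\mathrm{an}}
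\newcommand{\nr}{\mathrm{nr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title[Top Galois cohomology of function fields]{Top Galois cohomology of function fields of varieties over local and global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a $d$-dimensional variety over a non-archimedean local field or a global field, and let $m$ be invertible in $F$. We show that any finitely many classes in $H^{d+2}(F,\mu_m^{\otimes(d+1)})$ which vanish over the real closures of $F$ can be written as $\chi\cup(f_1)\cup\dots\cup(f_d)\cup(g_j)$, with the same character $\chi$ and the same functions $f_i$. No condition is imposed on the dimension, on the residue characteristics, on roots of unity, or on the power of $2$ dividing $m$. This extends theorems of Parimala--Suresh, Suresh and Gosavi on curves.
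\end{abstract}

\maketitle

\section{Introduction}

Over a local or a global field, every Brauer class is represented by a cyclic algebra. In cohomological terms, if $m$ is invertible in the field, every class of degree two with coefficients in $\mu_m$ is the cup product of a character and a Kummer class.

Now let $F$ be a function field in $d$ variables over such a field. Since the work of Kato \cite{Ka86}, the group $H^{d+2}(F,\mu_m^{\otimes(d+1)})$ is known to take over the arithmetic role of the Brauer group. Call an element of this group a \emph{symbol} if it is the cup product of a character and $d+1$ Kummer classes. This article addresses the question of whether every element is a symbol.

The question has been studied for curves. Suppose first that $m$ is prime and $\mu_m\subset F$. Parimala and Suresh gave a positive answer over local fields of residue characteristic different from $m$ \cite{PS10}, and over global function fields \cite{PS16}. Suresh \cite{Su20} extended this to all local and global fields, number fields being assumed totally imaginary if $m=2$. Gosavi \cite[Theorem 1.1]{Go21} allowed composite $m$ and dispensed with roots of unity, for curves over a local field whose residue characteristic does not divide $m$. The weaker problem of splitting such classes by extensions of small degree is considered in \cite{HHK22} and \cite{DPSU23}.

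We answer the question in every dimension and for every $m$.

\begin{theorem}\label{MAIN}
Let $K$ be a non-archimedean local field or a global field, let $F/K$ be finitely generated of transcendence degree $d\geq1$, and let $m$ be a positive integer invertible in $F$. Let $(\zeta_j)$ be a finite family of classes in $H^{d+2}(F,\mu_m^{\otimes(d+1)})$ which vanish over every real closure of $F$. Then there exist $\chi$ in $H^1(F,\Z/m\Z)$ and $f_1,\dots,f_d,g_j$ in $F^\times$ such that
\[
\zeta_j=\chi\cup(f_1)\cup\dots\cup(f_d)\cup(g_j)\qquad\text{for all }j.
\]
\end{theorem}

Gosavi's theorem is the case of one class, with $K$ local, $d=1$ and $m$ prime to the residue characteristic. Theorem \ref{MAIN} shows in particular that the $\zeta_j$ have a common cyclic splitting field of degree dividing $m$. Integers $m$ divisible by $\Char F$ are treated in Corollary \ref{ALL-M}.

The hypothesis on real closures is empty unless $m$ is even and $F$ is formally real. In that case it cannot be dropped. Take $F=\Q(x_1,\dots,x_d)$ and $m=2$. Consider the four orderings in which $x_1$ is infinitely close to $\pm\sqrt2$ and $x_2,\dots,x_d$ are successively smaller positive infinitesimals. Each element of $F^\times$ is negative at an even number of them, so a symbol is nonzero at $0$, $1$, $2$ or $4$ of them. But $(-1)^{d}\cup(x_1)\cup(x_1^2-2)+(-1)^{d+2}$ is nonzero at exactly three.

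As in \cite{PS10}, \cite{Su20} and \cite{Go21}, we first prove a local-global principle for divisibility (Theorem \ref{LGP}), and then construct a symbol which divides the given classes locally. Those papers work on regular models of $F$. Such models are not known to exist in general, and we use quotients of de Jong's alterations instead. The key point is Proposition \ref{CORNERS}: on the complement of a well chosen hypersurface, a class is determined by its restrictions to a fixed finite set of completions. The use of weights on complements of ample divisors goes back to Jannsen, Saito and Kerz (\cite{Ja16}, \cite{JS03}, \cite{KS12}). To reach the residue characteristic we combine it with Berkovich's theorem that the relevant ranks do not depend on the prime.

In Section \ref{PROOF} we construct a model which is regular at the finitely many points carrying the $\zeta_j$, and we construct $\chi$. The special case of the Grunwald--Wang theorem can prevent $\chi$ from being unramified at these points. We let it ramify and adjust the $f_i$ accordingly.

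\section{Preliminaries}

Local fields are non-archimedean. The fields $K$, $F$ and the integer $d$ are as in Theorem \ref{MAIN}, and $n=d+1$. Until the proof of that theorem, $m$ is a power of a prime $\ell\neq\Char K$. Let $B$ be the spectrum of the ring of integers of $K$, or the smooth projective curve with function field $K$ if $K$ is a global function field. A \emph{model} of $F$ is an integral scheme, flat and projective over $B$, with function field $F$. The letter $p$ denotes the residue characteristic of the closed point $\fp$ of $B$ under consideration.

\subsection{Galois cohomology}
We write $\{a_1,\dots,a_i\}$ for $(a_1)\cup\dots\cup(a_i)$. For a scheme or ring $V$ on which $\ell$ is invertible, put
\[
\HH(V)=H^{n+1}(V,\Q_\ell/\Z_\ell(n)).
\]
By the norm residue theorem \cite{Vo11}, for a field $E$ the group $H^{n+1}(E,\mu_m^{\otimes n})$ is the $m$-torsion subgroup of $\HH(E)$.

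\begin{defn}
A valuation $v\colon F^\times\to\R$ is \emph{full} if it extends the valuation of a closed point of $B$ and its value group $\Gamma_v$ has rational rank $n$.
\end{defn}

For such $v$ we have $\Gamma_v\cong\Z^n$, and the residue field $k(v)$ is finite. Fullness is preserved by extension and restriction along a finite extension $F'/F$. By the stability theorem \cite[Theorem 1.1]{Ku10},
\begin{equation}\label{STABLE}
[F':F]=\sum_{v'\mid v}[\Gamma_{v'}:\Gamma_v]\,[k(v'):k(v)].
\end{equation}
Let $F_v$ be the completion. A class \emph{vanishes at $v$} if it vanishes over $F_v$. If $K$ is global, the full valuations above $\fp$ correspond to those of the function fields obtained by extending scalars to $K_\fp$, and the completions are the same.

\begin{lemma}\label{LOCAL}
Let $v$ be full, and let $\theta\in H^1(F_v,\Z/m\Z)$ be unramified of order $m$.
\begin{enumerate}[label=\textup{(\alph*)}]
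\item The map $(a_1,\dots,a_i)\mapsto\theta\cup\{a_1,\dots,a_i\}$ factors through a homomorphism on $\bigwedge^i\Gamma_v$.
\item If $v(t_1),\dots,v(t_n)$ is a basis of $\Gamma_v$, then $\theta\cup\{t_1,\dots,t_n\}$ generates $H^{n+1}(F_v,\mu_m^{\otimes n})$.
\item Corestriction from any finite extension of $F_v$ is surjective on $H^{n+1}(-,\mu_m^{\otimes n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Units are norms from unramified extensions, so $\theta\cup(u)=0$ for every unit $u$. Since $\{a,a\}=\{-1,a\}$, this gives (a).

The strict henselization of $F$ at $v$ has transcendence degree $d$ over that of $K$. Hence $\cd_\ell F_v^{\nr}\leq n$ and $\cd_\ell F_v\leq n+1$, which gives (c). It also follows that
\[
H^{n+1}(F_v,\mu_m^{\otimes n})=H^1(k(v),K_n^M(F_v^{\nr})/m).
\]
This group is generated by the classes $\Cor_{E/F_v}(\theta'\cup\{a_1,\dots,a_n\})$, with $E/F_v$ finite unramified, $a_i\in E^\times$, and $\theta'$ an unramified character of $E$. By (a), such a class is a multiple of $\Cor(\theta')\cup\{t_1,\dots,t_n\}$. This proves (b).
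\end{proof}

\subsection{Alterations}\label{ALTERATIONS}
We use the following form of \cite[Theorem 5.13 and Corollary 5.15]{dJ97}.

\begin{theorem}[de Jong]
Let $\X_0$ be a model of $F$, let $Z_0\subsetneq\X_0$ be closed, and let $F_1/F$ be finite. There are a finite normal extension $F'/F$ containing $F_1$, a regular model $\X'$ of $F'$ which dominates $\X_0$ and is stable under $G=\Aut(F'/F)$, and a $G$-stable strict normal crossing divisor $D'\subset\X'$ containing the preimage of $Z_0$, such that distinct components of $D'$ in the same $G$-orbit are disjoint.
\end{theorem}

We call $(\X',D',G)$ a \emph{Galois alteration}, and attach the following notation to it. Let $\X$ be the space $\X'/G$ with the sheaf of those invariant functions which lie in $F$. It is a normal model of $F$ dominating $\X_0$. The map $\phi\colon\X'\to\X$ is finite and its fibers are the $G$-orbits. Let $U'$ and $U$ be the complements of $D'$ and $\phi(D')$ in the generic fibers. The \emph{strata} of $\X'$ are the connected components of intersections of components of $D'$, and the strata of $\X$ are their images. Distinct conjugates of a stratum are disjoint. A stratum of dimension zero is a \emph{corner}.

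Let $R$ be the local ring of a model at a regular closed point, with regular parameters $t_1,\dots,t_n$. Every nonzero element of $R$ is a finite sum $\sum u_at^a$ with units $u_a$ and pairwise incomparable exponents $a\in\mathbb N^n$, and the set of exponents is unique. Thus every ordering of the group $\Z^n$ in which the basis vectors are positive defines a valuation, with the same residue field as $R$. The archimedean orderings give exactly the full valuations centered at the closed point for which the $v(t_i)$ are linearly independent over $\Q$. We call these \emph{monomial}.

At a corner $x'$ of $\X'$ we take the $t_i$ to define $D'$. The stabilizer $G_{x'}$ preserves each component through $x'$. It is therefore the stabilizer of each of the valuations just defined. The restrictions to $F$ of the monomial valuations at $x'$ are called monomial at $\phi(x')$.

\subsection{Berkovich spaces}\label{BERKOVICH}
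Suppose that $K$ is local, and let $V$ be an affine $K$-variety of dimension $d$. By Artin's theorem $\cd_\ell V\leq n+1$, so $\HH(V)$ is divisible. If $V$ is also regular, then $H^i_c(\overline V,\Z/m\Z)=0$ for $i<d$, where $\overline V=V\otimes\overline K$. Poincar\'e duality and local duality give a perfect pairing $\langle\ ,\ \rangle$ between $H^d_c(V,\Z/m\Z)$ and $H^{n+1}(V,\mu_m^{\otimes n})$. So the Pontryagin dual of $\HH(V)$ is the finitely generated free $\Z_\ell$-module
\[
H^d_c(V,\Z_\ell)=H^d_c(\overline V,\Z_\ell)^{\Gal_K}.
\]

Let $|V^{\an}|$ be the topological space underlying the Berkovich analytification. Analytification commutes with \'etale cohomology and direct images with compact support, for all torsion coefficients \cite[\S7.1]{Be93}. Hence $H^d_c(|V^{\an}|,\Z)$ maps to $H^d_c(V,\Z_\ell)$. We need \cite[Theorem 1.1 and Corollary 1.2]{Be00}.

\begin{theorem}[Berkovich]\label{TATE}
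For every prime $\lambda\neq\Char K$, the residue characteristic included, the natural map
\[
H^d_c(|V^{\an}|,\Q)\otimes\Q_\lambda\longrightarrow H^d_c(\overline V,\Q_\lambda)^{\Gal_K}
\]
is an isomorphism.
\end{theorem}

If $V$ has function field $F$, the full valuations of $F$ are points of $V^{\an}$.

\begin{lemma}\label{POINT}
Let $K$ be local, let $V$ be regular and affine with function field $F$, and let $v$ be full. There is a class $c_v\in H^d_{\{v\}}(|V^{\an}|,\Z)$, independent of $V$ and $\ell$, and an isomorphism $\inv_v\colon\HH(F_v)\to\Q_\ell/\Z_\ell$, such that $\langle c_v,\gamma\rangle=\inv_v(\gamma)$ for all $\gamma\in\HH(V)$.
\end{lemma}

\begin{proof}
Choose $a_1,\dots,a_d\in F^\times$ whose values are linearly independent modulo $\Q$. Let $v_0$ be the restriction of $v$ to $F_0=K(a_1,\dots,a_d)$. The fiber of the proper map $|(\mathbb G_m^d)^{\an}|\to\R^d$ over $(v(a_i))_i$ is $\{v_0\}$. Let $c_{v_0}$ be the pullback of the orientation class at that point. Its image generates $H^d_c(\mathbb G^d_{m,\overline K},\Z/m\Z)$. Indeed, the K\"unneth formula reduces this to $d=1$, where the class is the coboundary of a function on $\{0,\infty\}$ with values $0$ and $1$. The pullback of $c_{v_0}$ to $V^{\an}$ is a sum $\sum_{w\mid v_0}c_w$, with $c_w$ supported at $w$. This defines $c_v$.

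The direct limit of the \'etale cohomology of the open neighborhoods of $w$ is the Galois cohomology of $F_w$ \cite[\S4.2]{Be93}. So pairing with $c_w$ factors through a homomorphism $\inv_w$ on $\HH(F_w)$. By duality, $\inv_{v_0}$ is surjective on $m$-torsion, and by Lemma \ref{LOCAL}(b) it is bijective.

By Lemma \ref{LOCAL}(c) and the norm residue theorem, $H^{n+1}(F_v,\mu_m^{\otimes n})$ is generated by corestrictions of Milnor symbols from $F_v(\mu_m)$. Weak approximation in $F(\mu_m)$ therefore gives $\gamma\in H^{n+1}(F,\mu_m^{\otimes n})$ which is a generator at $v$ and vanishes at the other $w\mid v_0$. By the projection formula, $\inv_v(\gamma)=\inv_{v_0}(\Cor_{F/F_0}\gamma)$. This has order $m$ by Lemma \ref{LOCAL}(c). So $\inv_v$ is bijective too.
\end{proof}

In particular the generator in Lemma \ref{LOCAL}(b) has order $m$, and the corestrictions in Lemma \ref{LOCAL}(c) are bijective. In the next lemma $K$ may be local or global.

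\begin{lemma}\label{REGULAR}
Let $R$ be the local ring of a model at a regular closed point $y$, with regular parameters $t_1,\dots,t_n$. Let $t=t_1\cdots t_b$ with $b\leq n$, and suppose that $t$ vanishes on the fiber through $y$. Let $\gamma\in\HH(R[1/t])$, and let $v$ be a full valuation centered at $y$. Then $\gamma$ vanishes at $v$ unless $b=n$ and $v$ is monomial. If $\gamma$ vanishes at one monomial valuation, it vanishes at all of them.
\end{lemma}

\begin{proof}
We may assume that $K$ is local. Suppose first that $\ell\neq p$. By absolute purity \cite[Expos\'e XVI]{ILO14}, the group $H^{n+1}(R^h[1/t],\mu_m^{\otimes n})$ is zero if $b<n$. If $b=n$, it is generated by $\theta\cup\{t_1,\dots,t_n\}$, with $\theta$ a character of $k(y)$ of order $m$. Both assertions follow from Lemmas \ref{LOCAL} and \ref{POINT}.

Suppose that $\ell=p$. Choose a regular affine open subset $V$ of the generic fiber containing $\Spec R[1/t]$, on which $\gamma$ is defined and $t_1,\dots,t_b$ are units. Apply the first case to a prime $\lambda\neq p$, and use Theorem \ref{TATE}. We find that $c_v=0$ in $H^d_c(|V^{\an}|,\Q)$ unless $b=n$ and $v$ is monomial. If $b=n$ and $v,w$ are monomial, we find that $ac_v=a'c_w$ for coprime nonzero integers $a,a'$. These relations then hold in the torsion-free group $H^d_c(V,\Z_p)$.

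It remains to see that $p\nmid aa'$. Let $\theta$ be an unramified character of $K$ whose order is a large power of $p$. Since $k(v)=k(w)$, the class $\theta\cup\{t_1,\dots,t_n\}\in\HH(V)$ has the same order at $v$ and at $w$, and this order exceeds one. Thus neither $a$ nor $a'$ is divisible by $p$.
\end{proof}

\section{Local-global principle with respect to corners}

In this section $K$ is local, with ring of integers $\cO$, uniformizer $\pi$ and residue field $k$. Fix a prime $\lambda\neq p$. For a prime $r\neq p$, let $K_r$ be obtained by adjoining $\pi^{1/r}$ to the unramified extension of degree $r$. It has degree $r^2$ over $K$. Let $\cO_r$ be its ring of integers, $k_r$ its residue field and $I_r$ its inertia group.

We first need to specialize a family without losing inertia. For related statements about curves on varieties in characteristic $p$, see \cite{EKS18}.

\begin{lemma}\label{INERTIA}
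Let $\cP=\mathbb A^N_{\cO}$, let $j\colon\cP_K\to\cP$ be the inclusion, and let $\LL$ be a constructible $\Q_\lambda$-sheaf on $\cP_K$. There is a dense open $W\subset\cP_k$ with the following property. For all large primes $r$, every $\bar u\in W(k_r)$ has a nonempty open set of lifts $u\in\cP(\cO_r)$ for which the map of geometric stalks $(j_*\LL)_{\bar u}\to\LL_u^{I_r}$ is bijective.
\end{lemma}

\begin{proof}
Remove from $\cP$ the closure of the locus where $\LL$ is not lisse. Choose a lattice in $\LL$, and let $Q$ be a finite \'etale Galois cover of the generic fiber trivializing it modulo $\lambda$. Choose $e$ prime to $p$ and divisible by $p-1$, and put $\pi_0=\pi^{1/e}$ and $K_0=K^{\nr}(\pi_0)$. If $e$ is sufficiently divisible, the inertia group of $Q_{K_0}$ at the generic point of the special fiber is a $p$-group $P$.

This generic point has an \'etale neighborhood $\cP_0$ in $\cP\otimes\cO_{K_0}$ over whose generic fiber $Q$ is induced from a $P$-cover $Q_0$. After shrinking $\cP_0$, its normalization in $Q_0$ is regular with regular reduced special fiber. By the usual normal forms of Kummer and Artin--Schreier theory, we may also assume that each quotient of $Q_0$ of degree $p$ has one of the equations
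\[
X^p=\pi_0^ib,\qquad X^p=1+\pi_0^ib,\qquad X^p-X=\pi_0^{-i}b .
\]
Here $0<i<p\operatorname{ord}_{\pi_0}(p)/(p-1)$ in the second case, and $i>0$ in the third. The function $b$ is a unit on $\cP_0$, and if $p\mid i$ the differential $d\bar b$ vanishes nowhere on the special fiber. Take $W$ inside the image of $\cP_0$.

Let $z$ be a point of $\cP_0$ above $\bar u\in W(k_r)$. For large $r$ there is $\xi\in k_r^N$ on which none of these finitely many linear forms $d\bar b(z)$ vanishes. Take any
\[
u\equiv[\bar u]+\pi^{1/r}[\xi]\pmod{\pi^{2/r}},
\]
where brackets denote Teichm\"uller lifts. Assume that $r>e$ and $r\neq\lambda$. Let $\varpi$ be a uniformizer of $K_0K_r$. Then $\pi_0$ has order $r$ and $\pi^{1/r}$ has order $e$.

If $p\nmid i$, the equation at $u$ is in normal form with respect to $\varpi$, with exponent $ir$. If $p\mid i$, then $b(u)=c^p+\varpi^e\cdot(\text{unit})$ for a Teichm\"uller element $c$. Eliminating $c^p$ gives a normal form with exponent $e$, $ir+e$ or $ir-e$ in the three cases. All these exponents are prime to $p$. So no quotient of degree $p$ splits at $u$ over $K_0K_r$. As $P$ is a $p$-group, the fiber of $Q_0$ is connected.

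Let $T$ be the generic fiber of the strict henselization of $\cP$ at $\bar u$. The sheaf $\LL|_T$ becomes constant after adjoining $\pi_0$, passing to $Q_0$, and then passing to a pro-$\lambda$ cover. By Abhyankar's lemma, the last step can be achieved by extracting all $\lambda$-power roots of $\pi_0$. This tower stays connected under pullback along $u\colon\Spec K_r^{\nr}\to T$. For the first step this holds since $r\nmid e$, and for the second we have just proved it. For the third it holds since $\pi_0$ then has order $r$ times a power of $p$. Hence $I_r$ and $\pi_1(T)$ have the same image in $\Aut(\LL_u)$.
\end{proof}

Assume now that $\mu_\ell\subset K$. Let $(\X',D',G)$ be a Galois alteration such that $D'$ contains the special fiber. Let $S$ be the set of corners of $\X$, and fix a monomial valuation $v_x$ at each $x\in S$. Fix $\nu\geq1$ and let $\cI=\prod_{x\in S}\fm_x^\nu\subset\cO_\X$. Let $\cL$ be an ample line bundle and $\mathcal N$ any line bundle on $\X$, and put $\cM=\mathcal N\otimes\cL^{e}$. For a section $s$ of $\cM$ over an extension of $K$, let $U_s$ and $U'_s$ be the loci $s\neq0$ in the base changes of $U$ and $U'$. They are affine when $\cM$ is ample.

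\begin{prop}\label{CORNERS}
Let $e$ be sufficiently large, and let $\bar s$ be a generator of $\cM/\cI\cM$. For all large primes $r$ there is a nonempty open set of sections $s\in H^0(\X,\cM)\otimes\cO_r$ lifting $\bar s$ with the following property. If $\eta\in\HH(U_s)$ vanishes at all extensions to $FK_r$ of the $v_x$, $x\in S$, then $\eta$ vanishes in $\HH(FK_r)$.
\end{prop}

\begin{proof}
Let $c_x$ be the pullback of $c_{v_x}$ to $|U'^{\an}|$. It is $G$-invariant, and pairing with it is $\inv_{v_x}\circ\Cor$, where $\Cor$ is corestriction to $F$. We shall choose $s$ so that the $c_x$ form a basis of $H^d_c(U'_s,\Z_\ell)^G$.

\emph{Step 1: a family of sections.} For $x\in S$ choose a corner $x'$ above it. In the semi-local ring of $\X'$ at all its corners, choose equations $t_1,\dots,t_n$ of the components of $D'$ through $x'$. Choose also a unit $a$ of this ring which is close to $1$ at the other corners, and which at $x'$ is close to a unit whose $\ell$-th root generates an unramified extension of degree $\ell$. Such a unit exists already in the unramified extension of $\cO$ with residue field $k(x')$. Identify $\mu_\ell$ with $\Z/\ell\Z$ and put $\gamma_x=\{a,t_1,\dots,t_n\}\in H^{n+1}(F',\mu_\ell^{\otimes n})$. The extensions of the $v_y$ to $F'$ have distinct centers, so
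\begin{equation}\label{DUAL}
\langle c_y,\gamma_x\rangle\neq0\iff y=x\qquad(x,y\in S).
\end{equation}
All the $\gamma_x$ are defined on $U'\setminus\phi^{-1}(Z)$ for some closed $Z\subset\X$ disjoint from $S$.

For large $e$, choose a lift $s_0$ of $\bar s$ vanishing on $Z$. Choose generators $s_1,\dots,s_N$ of the $\cO$-module $H^0(\X,\cI\cM)$; they generate $\cM$ outside $S$. For $u$ in $\cP=\mathbb A^N_\cO$, put $s_u=s_0+\sum u_is_i$. The map $u\mapsto s_u$ on $\cO_r$-points is open.

\emph{Step 2: independence modulo $\ell$.} We claim that for every $u\in\cP(\cO_r)$ the $c_x$ are linearly independent in $H^d_c(\overline{U'_{s_u}},\Z/\ell\Z)$. For $u=0$ this follows from \eqref{DUAL}.

In general, work over the completion of $\overline K$. Let $f\colon V\to\mathbb A^1$ be the family with fibers $U'_{s_{\tau u}}$, $\tau\in\mathbb A^1$. The total space and the fibers are affine local complete intersections, of dimensions $d+1$ and $d$. So $R^if_!\Z/\ell\Z=0$ for $i<d$, and $\mathcal F=R^df_!\Z/\ell\Z$ satisfies
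\[
H^0_c(\mathbb A^1,\mathcal F)=H^d_c(V,\Z/\ell\Z)=0.
\]
Thus $\mathcal F$ has no nonzero section with finite support.

At the finitely many points supporting the $c_x$ we have $|s_i/s_0|<1$ for $i\geq1$. Hence there are an open neighborhood $\Omega$ of these points and an open disc $\mathbb D$ about $0$ of radius greater than one such that $\Omega\times\mathbb D\subset V^{\an}$. A linear combination $c$ of the $c_x$ therefore defines a section of $\mathcal F^{\an}$ over $\mathbb D$, whose value at $\tau$ is the class of $c$ in the fiber.

Suppose that this section vanishes at $\tau=1$. It then vanishes near $1$. The sheaf is locally constant outside a finite set of classical points, whose complement in $\mathbb D$ is connected. So the section vanishes on that complement, and therefore everywhere. Evaluating at $\tau=0$ proves the claim.

\emph{Step 3: choice of the reduction.} Let $\mathcal H\subset\X'\times_\cO\cP$ be the zero scheme of $s_u$. It is an affine space bundle over the complement of the corners. So $\mathcal H+D'\times\cP$ is a strict normal crossing divisor. Let $Y_i$ be the disjoint union of the $i$-dimensional strata of $\X'$ in the special fiber. We claim that for all large primes $r$, any given dense open subset of $\cP_k$ contains a $k_r$-point $\bar u$ such that:
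\begin{enumerate}[label=(\roman*)]
\item for all $a$ and $i$, the geometric cohomology $H^a(Y_i\cap\mathcal H_{\bar u},\Q_\lambda)$ is pure of weight $a$;
\item for each one-dimensional stratum $C\subset\X_k$, the section $s_{\bar u}$ vanishes at exactly one closed point of $C\otimes k_r$.
\end{enumerate}
The scheme $(Y_i\times\cP_k)\cap\mathcal H$ is smooth over $k$ and proper over $\cP_k$. Its direct image is pure, so (i) holds on the dense open set where the cohomology sheaves are lisse \cite[6.2.5 and 6.2.6]{De80}.

For (ii), let $T$ be the union of the curves $C$, and $\widetilde T$ its normalization. Choose an effective divisor $\mathfrak n$ on $\widetilde T$ with $\cO_{\widetilde T}(-\mathfrak n)\subset\cI\cO_T$, whose support is the preimage of $S$ and of the singular points of $T$. For large $e$, some lift $s'$ of $\bar s$ has no zero on this support. By Dirichlet's theorem for function fields, every ray class modulo $\mathfrak n$ of large degree on a component of $\widetilde T$ contains a prime divisor. So for large $e$ there is a section of $\cM$ on $\widetilde T$, congruent to $s'$ modulo $\mathfrak n$, whose divisor on each component is prime. By Serre vanishing it is the restriction of $s_{\bar u_0}$ for some $\bar u_0\in\cP(k)$.

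Near $\bar u_0$, the zero schemes of $s_u$ on the curves $C$ form finite \'etale covers of $\cP_k$. Consider the scheme of simultaneous isomorphisms between these covers and the constant covers given by their fibers at $\bar u_0$. It is \'etale over $\cP_k$ and has a $k$-point, so it has a geometrically irreducible component. By the Lang--Weil estimates, for large $r$ it has $k_r$-points above any given dense open set. Their images satisfy (ii) once $r$ is prime to the degrees of the zeros of $s_{\bar u_0}$.

\emph{Step 4: the rank.} Let $\iota\colon\mathcal V\to\X'\times\cP$ be the complement of $\mathcal H$ and of the horizontal components of $D'\times\cP$, and let $f\colon\mathcal V\to\cP$ be the projection. Write $j$ for inclusions of generic fibers, and put $\LL=j^*R^df_!\Q_\lambda$. Choose $\bar u$ as in Step 3 inside the set $W$ of Lemma \ref{INERTIA}. Let $u$ be one of the lifts given by that lemma, and put $s=s_u$. We claim that
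\begin{equation}\label{RANK}
\operatorname{rank}H^d_c(U'_s,\Z_\ell)^G\leq|S|.
\end{equation}
For a $\Q_\lambda$-vector space $M$ with commuting actions of $G$ and of the geometric Frobenius of $k_r$, let $\mult M$ be the multiplicity of the eigenvalue $1$ on $M^G$. By Theorem \ref{TATE} for $\ell$ and for $\lambda$, the rank in \eqref{RANK} is at most $\mult\LL_u^{I_r}=\mult(j_*\LL)_{\bar u}$.

Resolve $\iota_!\Q_\lambda$ by the constant sheaves on the intersections of the removed divisors, and apply absolute purity to each. This shows that the cone of $\iota_!\Q_\lambda\to Rj_*j^*\iota_!\Q_\lambda$ is an iterated extension of shifts of sheaves $\Q_\lambda(-b)$, $b\geq1$, on closed subschemes of the special fiber. Frobenius eigenvalues on the cohomology of a proper scheme are algebraic integers \cite[3.3.3]{De80}, so these sheaves contribute no eigenvalue $1$. Push forward along the proper map to $\cP$. Since $j^*R^if_!\Q_\lambda=0$ for $i<d$, we obtain
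\[
\mult(j_*\LL)_{\bar u}=\mult H^d_c(\mathcal V_{\bar u}).
\]
Here and in the rest of this step, cohomology is geometric with coefficients in $\Q_\lambda$.

On the special fiber of $\X'$, extend by zero the constant sheaf on the complement of the horizontal components of $D'$. This sheaf has a resolution with the constant sheaf on $Y_i$ in degree $d-i$. Ordering the $G$-orbits of components of $D'$ makes the resolution $G$-equivariant. Hence
\[
\mult H^d_c(\mathcal V_{\bar u})\leq\sum_{i=0}^d\mult H^i_c(Y_i\setminus\mathcal H_{\bar u}).
\]
The term $i=0$ equals $|S|$ if $r$ is prime to the degrees of the corners. For $i\geq1$ we use the exact sequence
\[
H^{i-1}(Y_i)\to H^{i-1}(Y_i\cap\mathcal H_{\bar u})\to H^i_c(Y_i\setminus\mathcal H_{\bar u})\to H^i(Y_i).
\]
The last group has weight $i>0$. For $i\geq2$ the second has weight $i-1>0$, by (i). For $i=1$, the first map is surjective on the invariants of $G$ and Frobenius, by (ii). So all terms with $i\geq1$ vanish, and \eqref{RANK} follows.

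\emph{Step 5: conclusion.} By Step 2 and \eqref{RANK}, the $c_x$ form a basis of the free module $H^d_c(U'_s,\Z_\ell)^G$. This module is dual to the group of coinvariants $\HH(U'_s)_G$.

Let $\eta$ be as in the statement. Since $\HH(U_s)$ is divisible, we can write $\eta=[F':F]\eta_1$. The pullback $\gamma\in\HH(U'_s)$ of $\eta_1$ has corestriction $\eta$ in $\HH(FK_r)$. Therefore
\[
\langle c_x,\gamma\rangle=\inv_{v_x}(\Cor_{FK_r/F}\eta)=0\qquad(x\in S).
\]
So $\gamma$ is zero in the coinvariants, and its corestriction $\eta$ is zero in $\HH(FK_r)$.
\end{proof}

\section{Local-global principle for divisibility}

From now on $K$ is local or global. In the global case we use \cite[Theorem 0.1]{Ja16}.

\begin{theorem}[Jannsen]\label{JANNSEN}
Let $X$ be a geometrically integral variety of dimension $d$ over a global field $K$. Restriction maps $H^{n+1}(K(X),\mu_m^{\otimes n})$ injectively into the direct sum of the groups $H^{n+1}(K_\fp(X),\mu_m^{\otimes n})$, taken over all places $\fp$ of $K$.
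\end{theorem}

\begin{theorem}\label{LGP}
Let $\alpha\in H^n(F,\mu_m^{\otimes d})$ and $\zeta\in H^{n+1}(F,\mu_m^{\otimes n})$ vanish over every real closure of $F$. Let $\Phi$ be a Cartier divisor on a model of $F$, supported in finitely many closed fibers. Suppose that for every full valuation $v$ there is a local equation $g_v\in F^\times$ of $\Phi$ at the center of $v$ such that $\zeta=\alpha\cup(g_v)$ over $F_v$. Then $\zeta=\alpha\cup(g)$ for some $g\in F^\times$.
\end{theorem}

Taking $\alpha=0$ and $\Phi=0$ gives a Hasse principle. For curves, and for coefficients prime to the residue characteristics, it is a form of the results of \cite{Ka86} and \cite{KS12}.

\begin{corollary}\label{HASSE}
A class in $H^{n+1}(F,\mu_m^{\otimes n})$ which vanishes at all full valuations and over all real closures is zero.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{LGP}]
By the projection formula, it suffices to find $g$ over an extension of $F$ of degree prime to $\ell$. The hypotheses persist under finite extensions. So we may assume that $\mu_\ell\subset K$.

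\emph{The local case.} Choose a Galois alteration of the given model such that $D'$ contains the special fiber and $\alpha,\zeta$ are defined on $U$. Pull $\Phi$ back to $\X$. We apply Proposition \ref{CORNERS} with $\cM=\cL^e(-\Phi)$ and $m\mid e$. We take $\nu$ so large that $\nu\,v_x(\fm_x)>2v_x(m)$ for all $x\in S$. Let $\sigma$ be a rational section of $\cL$ which is a generator along $S$, and let $\bar s$ be given by $g_{v_x}\sigma^e$ at $x$.

For $s$ as in the proposition, put
\[
g=s/\sigma^e,\qquad\eta=\zeta-\alpha\cup(g).
\]
The $m$-th roots of $s$ in $\cL^{e/m}$ form a $\mu_m$-torsor over $U_s$ with generic class $(g)$. So $\eta$ is defined on $U_s$. By Hensel's lemma, $g/g_{v_x}$ is an $m$-th power in the completion at every extension of $v_x$, so $\eta$ vanishes there. Hence $\eta=0$ over $FK_r$. Taking $r\neq\ell$ proves the theorem, and Corollary \ref{HASSE}, for local $K$.

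\emph{The global case: preparation.} By Gabber's theorem \cite[Expos\'e X, Theorem 2.1]{ILO14}, after replacing $F$ by an extension of degree prime to $\ell$ and enlarging $K$ inside it, we may assume the following. The field $F$ is the function field of a smooth projective geometrically connected variety $X_0$, and $\alpha,\zeta$ are defined outside a strict normal crossing divisor $D_0$ with smooth strata. Choose a model $\X_0$ with generic fiber $X_0$. Choose a finite set $\Sigma$ of closed points of $B$, containing those of residue characteristic $\ell$ and those below $\Phi$, outside which all these data spread out.

Let $P\in X_0$ be a point where $d$ components of $D_0$ meet. We write $t_1,\dots,t_d$ for local equations of these components and $\overline P$ for the closure of $P$ in $\X_0$. The iterated residues of $\alpha$ and $\zeta$ at $P$ are classes $\chi_P\in H^1(K(P),\Z/m\Z)$ and $\zeta_P\in\Br(K(P))$, unramified outside $\Sigma$.

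Take a Galois alteration of a model which dominates $\X_0$ and carries $\Phi$, such that $D'$ contains the preimage of the closure of $D_0$ and the fibers over $\Sigma$. Consider a horizontal one-dimensional stratum $C'\subset\X'$ lying over some $\overline P$. Call $C=\phi(C')$ \emph{distinguished} if the orders of $t_1,\dots,t_d$ along the $d$ components of $D'$ through $C'$ form a nonsingular matrix.

In that case, let $w_C$ be the restriction to $F$ of the lexicographic valuation of rank $d$ defined by these components. It is centered at $P$ and the $w_C(t_i)$ are independent. So they generate its value group, and its residue field is $K(P)$. In particular $C$ has function field $K(P)$.

Choose a finite set $\Sigma'$ of closed points, disjoint from $\Sigma$, such that outside $\Sigma\cup\Sigma'$ the one-dimensional strata of $\X$ are horizontal and pairwise disjoint, and each distinguished one maps isomorphically onto its $\overline P$. Choose a closed point $\fp_0\notin\Sigma\cup\Sigma'$ above which all $\chi_P$ are locally trivial.

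\emph{Choice of the section.} Let $\cL$ be very ample on $\X$, and let $\cM=\cL^e(-\Phi)$ with $e$ large and sufficiently divisible. Take a large prime $r$. By Krasner's lemma there is an extension $K'/K$ of degree $r^2$ with $K'\otimes K_\fp\cong(K_\fp)_r$ for all $\fp\in\Sigma$. For a nonzero section $s$ of $\cM$ over $K'$, define $g$ and $\eta$ as before. We impose three conditions.
\begin{enumerate}[label=(\roman*)]
\item At $\fp\in\Sigma$, the section $s$ lies in the open set provided by the local case, applied to a connected component of $\X'\otimes\cO_{K_\fp}$ and its stabilizer. Thus $\eta$ vanishes over $K'_\fp(X_0)$.
\item Above $\fp\in\Sigma'$, the section $s$ is integral, and the residue field of each closed point at which it vanishes has degree over $k(\fp)$ divisible by $\ell^h$. Here $h$ is fixed with $\ell^h\geq m[K(P):K]$ for all $P$.
\item At all other finite places not above $\fp_0$, the section $s$ is integral. Over these places it has at most one zero $\fq_C$ on the base change of each distinguished $C$, and this zero is simple.
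\end{enumerate}

Condition (ii) follows from a congruence modulo $\fp$. Indeed, let $\sigma_0,\dots,\sigma_b$ generate $\cL$ on the fiber over $\fp$, and let $\vartheta$ have degree $\ell^a$ over $k(\fp)$. At a zero $y$ of the norm of $\sum\vartheta^i\sigma_i$, a conjugate of $\vartheta$ has degree at most $b$ over $k(y)$. For large $a$ this forces $\ell^h\mid[k(y):k(\fp)]$. We require $s$ to reduce to the $(e/\ell^a)$-th power of this norm, which lifts for large $e$.

To satisfy all three conditions, choose local sections above $\Sigma\cup\Sigma'$ satisfying (i) and this congruence, and nonzero on the generic fibers of the distinguished curves. By Dirichlet's theorem in the field $K(C)K'$, there is a rational section $b_C$ of $\cM$ along each distinguished curve which is close to these local values and has the zeros and integrality required in (iii). For large $e$, restriction of sections to the union of the distinguished curves is surjective over $K$, and over the local rings of $B$ outside $\Sigma\cup\Sigma'$. So the affine space of sections restricting to the $b_C$ has suitable local points everywhere. Strong approximation away from $\fp_0$ and the infinite places gives $s$.

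\emph{Reciprocity.} The class $\eta$ vanishes over the function field of $X_0$ over each archimedean completion of $K'$. This is because the cohomology of such a field in degrees greater than $d$ is detected by its real closures \cite[\S9]{Sc94}.

For distinguished $C$, the iterated residue of $\eta$ at $w_C$ is
\[
\pm\zeta_P\pm\chi_P\cup(b_C)\in\Br(K(P)K'),
\]
where $b_C$ is regarded as a scalar modulo $m$-th powers by trivializing $\cL$. This Brauer class is trivial at the infinite places, and above $\Sigma$ by (i). At the remaining places $\zeta_P$ is trivial and $\chi_P$ is unramified. Moreover $\chi_P$ is trivial above $\fp_0$, and by (ii) it is trivial at the zeros of $b_C$ above $\Sigma'$. So the class is trivial at every place except possibly $\fq_C$. By the reciprocity law it is trivial there too. Since the zero is simple, $\chi_P$ is trivial at $\fq_C$.

\emph{Vanishing.} Let $v$ be a full valuation of $FK'$ above $\fp\notin\Sigma$, with center $y$ on $\X_0$. Apply purity to the complement of the closure of $D_0$ in $\Spec\cO^h_{\X_0,y}$. It shows that $\zeta$ vanishes at $v$. It also shows that $\alpha$ vanishes at $v$ unless $y$ lies on some $\overline P$, in which case
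\[
\alpha=\pm\chi_P(y)\cup\{t_1,\dots,t_d\}\quad\text{at }v.
\]
We claim that $\alpha\cup(g)$ vanishes at $v$. By Lemma \ref{LOCAL}(a) we may assume that the $v(t_i)$ are independent and that $v(g)\notin m\Gamma_v$. We may also assume that $\fp\neq\fp_0$. Then $s$ vanishes at the center of $v$.

If $\fp\in\Sigma'$, then $\chi_P(y)$ is trivial over $k(v)$ by (ii). Otherwise, extend $v$ to $F'K'$. At its center on $\X'$, the $t_i$ are units times monomials in the equations of $D'$. Since their values are independent, their orders along some $d$ of these components form a nonsingular matrix. So the center of $v$ on $\X$ lies on a distinguished curve $C$ above $\overline P$. By (iii) the valuation is centered at $\fq_C$, and again $\chi_P(y)$ is trivial over $k(v)$. This proves the claim.

Thus $\eta$ vanishes at all full valuations not above $\Sigma$. By the local case of Corollary \ref{HASSE} and what precedes, it vanishes over the function field of $X_0$ over every completion of $K'$. Theorem \ref{JANNSEN} gives $\eta=0$.
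\end{proof}

\section{Proof of the main theorem}\label{PROOF}

Fix the finite family $(\zeta_j)$ in $H^{n+1}(F,\mu_m^{\otimes n})$. Let $\Supp$ be the set of full valuations at which some $\zeta_j$ is nonzero. It lies above a finite set $\Sigma$ of closed points of $B$; in the global case this follows from \cite[Proposition 1.2]{Ja16}. Fix an affine open subset $U_0$ of the generic fiber of a model, on which all $\zeta_j$ are defined. Call a Galois alteration of this model \emph{adapted} if $D'$ contains the fibers over $\Sigma$ and $U$ maps to $U_0$.

\begin{lemma}\label{SUPPORT}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For an adapted alteration, $\Supp$ is the set of all monomial valuations at a certain set of corners of $\X$.
\item For each finite extension $F_1/F$ there is a finite subset of $F_1^\times$ whose values generate $\Gamma_w$ for every valuation $w$ of $F_1$ above $\Supp$.
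\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\fp\in\Sigma$. By divisibility, $\zeta_j=[F':F]\gamma$ with $\gamma\in\HH(U_0\otimes K_\fp)$. Let $v'$ be a full valuation of $F'$ above $\fp$, with restriction $v$ and stabilizer $G_{v'}$. Over $F_v$ we have
\[
\zeta_j=\Cor_{F'_{v'}/F_v}\bigl([G:G_{v'}]\,\gamma\bigr),
\]
and this corestriction is injective. By Lemma \ref{REGULAR}, the class is zero unless $v'$ is monomial at a corner $x'$. In that case $G_{v'}=G_{x'}$, and we apply the last assertion of that lemma to $[G:G_{x'}]\gamma$.

(b) Take an adapted alteration with $F_1\subset F'$, and a corner $x'$. Consider the compact space of orderings $o$ of $\Z^n$ in which the basis vectors are positive. Let $\Gamma_o\subset\Z^n$ be the value group of $F_1$ for the valuation at $x'$ defined by $o$. The stabilizer of this valuation and its residue degree over $F_1$ do not depend on $o$. By the fundamental inequality and \eqref{STABLE}, there is therefore a number $\epsilon$ such that $[\Z^n:\Gamma_o]\leq\epsilon$ for all $o$, with equality if $o$ is archimedean.

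Given $o$, choose finitely many elements of $F_1^\times$ whose values generate $\Gamma_o$. Their values are constant on a neighborhood of $o$. For archimedean $o'$ in this neighborhood we get $\Gamma_o\subset\Gamma_{o'}$, and comparison of indices gives equality. Now use compactness and (a).
\end{proof}

For $v\in\Supp$ above $\fp$, let $K_v$ be the algebraic closure of $K_\fp$ in $F_v$. The degrees $[K_v:K_\fp]$ are bounded. Indeed, by (a) the residue degree is at most the degree of a corner, and the ramification index divides the orders of a uniformizer of $K_\fp$ along the components of $D'$ through that corner.

Choose a finite Galois extension $K_2/K$ containing $\mu_{\ell m}$. At each $\fp\in\Sigma$ of residue characteristic $\ell$, we require its completion to contain all extensions of $K_\fp$ of degree at most twice this bound. For each field between $F$ and $FK_2$, choose a finite set as in (b), whose members we call \emph{generators}. For the rest of this section, fix an adapted alteration with $FK_2\subset F'$ such that the divisors of all generators are supported in $D'$.

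\begin{prop}\label{MODEL}
There is a normal model $\Y$ of $F$ on which the centers of the valuations in $\Supp$ form a finite set $\mathcal S$ of regular points. Moreover, there are $t_1,\dots,t_n\in F^\times$ such that at each $y\in\mathcal S$ they form a regular system of parameters, $t_1\cdots t_n$ vanishes on the fiber through $y$, and the $\zeta_j$ are defined on $\cO_{\Y,y}[1/t_1\cdots t_n]$.
\end{prop}

\begin{proof}
Let $a_1,\dots,a_b$ be the generators of $F$. Let $x'$ be a corner above one of those in Lemma \ref{SUPPORT}(a), with local ring $R'$ and equations $t'_1,\dots,t'_n$ of $D'$. Each $a_i$ is a unit times a Laurent monomial in the $t'_k$. The exponents define a homomorphism $\Z^b\to\Z^n$. Its image is $\Gamma_v$ for every monomial $v$ at $\phi(x')$. The transpose embeds the orthant $\R^n_{\geq0}$ as a rational cone in $\R^b$.

Choose a smooth projective fan $\Delta_0$ in $\R^b$ in which each of these finitely many cones is a union of cones. Let $\Delta$ be its barycentric subdivision, again smooth and projective. Say that a ray of $\Delta$ has \emph{color} $i$ if it is the barycenter of an $i$-dimensional cone of $\Delta_0$. The $a_i$ define a rational map from $\X$ to the toric $B$-scheme of $\Delta$. Let $\Y$ be the normalization of the closure of its graph, and $\Y'$ the normalization of $\Y$ in $F'$.

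Let $v'$ be monomial at $x'$, with restriction $v$ and centers $y'\in\Y'$ and $y\in\Y$. The vector $(v(a_i))_i$ lies in the relative interior of an $n$-dimensional cone of $\Delta$, which is contained in an $n$-dimensional cone of $\Delta_0$. So this cone has one ray of each color $1,\dots,n$. The corresponding chart has coordinates $z_1,\dots,z_n,z_{n+1}^{\pm1},\dots,z_b^{\pm1}$, where $z_i$ defines the divisor of color $i$ for $i\leq n$. The functions $z_{n+1},\dots,z_b$ are units of $R'$. For $i\leq n$, the function $z_i$ is a unit times $t'^{\beta_i}$, and $\beta_1,\dots,\beta_n$ is a basis of $\Gamma_v\subset\Z^n$.

Let $M=\Z^n\cap\sum\R_{\geq0}\beta_i$. It contains $\mathbb N^n$. The ring $R'[t'^\beta:\beta\in M]$ is integral over $R'[z_1,\dots,z_n]$, and it is normal by \cite[Theorems 4.1 and 8.2]{Ka94}. So $\cO_{\Y',y'}$ is its localization at the maximal ideal generated by the $t'^\beta$, $\beta\neq0$. In particular there are only finitely many centers $y'$, and $k(y')=k(v')$. The stabilizer of $y'$ is $G_{x'}$, which is also that of $v'$, so $k(y)=k(v)$.

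The length of $\cO_{\Y',y'}/(z_1,\dots,z_n)$ is at most the number of lattice points in $\sum[0,1)\beta_i$, which is $[\Gamma_{v'}:\Gamma_v]$. Write $e(z;-)$ for the multiplicity of the ideal $(z_1,\dots,z_n)$. The projection formula for multiplicities and \eqref{STABLE} give
\begin{align*}
[F':F]\,e(z;\cO_{\Y,y})&=[G:G_{x'}]\,[k(v'):k(v)]\,e(z;\cO_{\Y',y'})\\
&\leq[G:G_{x'}]\,[k(v'):k(v)]\,[\Gamma_{v'}:\Gamma_v]=[F':F].
\end{align*}
So $e(z;\cO_{\Y,y})=1$. The ring $\cO_{\Y,y}$ is excellent and normal. By Nagata's criterion \cite[Theorem 40.6]{Na62} it is regular, with regular parameters $z_1,\dots,z_n$.

Finally, let $t_i$ be an equation, on the semi-local ring at $\mathcal S$, of the pullback of the sum of all toric divisors of color $i$. At $y$ it is a unit times $z_i$. Each $t'_k$ divides a power of $z_1\cdots z_n$ in $\cO_{\Y',y'}$, which gives the remaining assertions.
\end{proof}

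Let $A$ be the semi-local ring of $\Y$ at $\mathcal S$. For each $y\in\mathcal S$ fix $v_y\in\Supp$ centered at $y$. It is monomial with respect to $t_1,\dots,t_n$.

\begin{prop}\label{CHARACTER}
There is $\chi\in H^1(A[1/\ell],\Z/m\Z)$, vanishing over every real closure of $F$, with the following property. After multiplying the $t_i$ by units of $A$, the class $\chi\cup\{t_1,\dots,t_n\}$ generates $H^{n+1}(F_{v_y},\mu_m^{\otimes n})$ for all $y\in\mathcal S$.
\end{prop}

\begin{proof}
Let $L=F(\mu_{\ell m})$, and let $A_L$ be the normalization of $A$ in $L$. Identify $\mu_m$ with $\Z/m\Z$ over $L$. If $\ell=2$ and $\Char K=0$, let $\chi_0$ be a character of order $m$ of the cyclotomic $\Z_2$-extension of $\Q$. It is unramified outside $2$, it is trivial over $\R$, and it reduces to $(2)$ modulo $2$. In all other cases let $\chi_0=0$. We take
\[
\chi=\chi_0+\Cor_{L/F}(h),\qquad h\in A_L^\times .
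\]
This is defined on $A[1/\ell]$. It vanishes over real closures because $L$ is not formally real.

We have to make $\chi\cup\{t_1,\dots,t_n\}$ nonzero modulo $\ell$ at each $v_y$. This depends only on $h$ and the unit factors modulo high powers of the maximal ideals above $y$. So by the Chinese remainder theorem we may treat one $y$ at a time. Put $v=v_y$, and let $v',y',x'$ be as in the previous proof. Let $w=v'|_L$, and let $\widehat A_w$ be the completion of $A_L$ at the center of $w$. The extensions of $v$ to $L$ have distinct centers on $A_L$, since $v'$ and $y'$ have the same stabilizer. We take $h$ close to a unit $c$ of $\widehat A_w$ at the center of $w$, and close to $1$ at the other centers. Then $\chi=\chi_0+\Cor_{L_w/F_v}(c)$ over $F_v$. If this character is unramified and nonzero modulo $\ell$, we are done by Lemma \ref{LOCAL}(b).

\emph{Case 1: $\ell\neq p$.} Both $\chi_0$ and $L_w/F_v$ are unramified, and $\widehat A_w$ has residue field $k(w)$. As $c$ varies, $\Cor(c)$ runs through all unramified characters with values in $\Z/m\Z$. So a suitable $c$ exists.

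In the remaining cases $\ell=p$, so $\Char K=0$. Put $E=K_v(\mu_{\ell m})$. The ring $\widehat\cO_{\Y',y'}$ contains the integers of the completion of $K_2$, hence those of $E$. Its invariants under $G_{x'}$ form $\widehat\cO_{\Y,y}$, and its invariants under the subgroup fixing $L$ form $\widehat A_w$. So every unit $c$ of $E$ lies in $\widehat A_w$. For such $c$, the character $\Cor_{L_w/F_v}(c)$ is the restriction of $\Cor_{E/K_v}(c)$.

\emph{Case 2: $\ell=p$ is odd.} By local duality, a character of $K_v$ of order $\ell$ is congruent modulo $\ell$ to $\Cor_{E/K_v}(c)$ for some unit $c$ if it kills every $a\in K_v^\times$ for which $E(a^{1/\ell})/E$ is unramified. By Kummer theory, such an $a$ is a root of unity times an $\ell$-th power in $K_v^{\nr}(\mu_\ell)$. So its valuation in $K_v$ is divisible by $\ell$. Hence the unramified characters of order $\ell$ are attained. They remain nonzero over $F_v$, because $K_v$ has residue field $k(v)$.

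\emph{Case 3: $\ell=p=2$.} Modulo $2$ we have $\chi=(\delta)$ with $\delta=2N_{E/K_v}(c)$. We first arrange that $\delta$ is not a square in $K_v$. If $2$ is not a square there, take $c=1$. Otherwise $[K_v:\Q_2]\geq2$, so the units of $K_v$ modulo squares form a space of dimension at least three. The units modulo norms of units form the inertia group of $E/K_v$, which has two generators. So the norm of some unit $c$ is not a square.

If $F_v(\sqrt\delta)/F_v$ is unramified, we are done. Otherwise it has ramification index two, by \eqref{STABLE}. By the choice of $K_2$, it is the completion at $v'$ of a field between $F$ and $FK_2$. One of the generators $z$ of that field satisfies $v'(z)\notin\Gamma_v$. Let $\bar z$ be its conjugate over $F_v$, and put $T=z+\bar z$ and $N=z\bar z$. Then $v(N)\notin2\Gamma_v$.

The element $z$ is a unit times a monomial at $x'$, and $\bar z$ is a $G_{x'}$-conjugate of $z$. So $z/\bar z$ is a unit at $x'$. It has norm one and the residue extension is trivial, so its residue is $1$. Therefore $T^2/N=z/\bar z+\bar z/z+2$ lies in the maximal ideal at $x'$. Being $G_{x'}$-invariant, it lies in the maximal ideal of $\widehat\cO_{\Y,y}$.

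Choose $b\in\widehat\cO_{\Y,y}$ with $X^2-X+b$ irreducible over $k(y)$. Then $\theta=(1-4b)$ is the unramified quadratic character of $F_v$. Consider the unit $u=1-bT^2/N$ of $\widehat\cO_{\Y,y}$. The element $\delta'=T^2-4N$ lies in $\delta F_v^{\times2}$, and
\[
\delta'+4Nu=T^2(1-4b).
\]
Modulo $2$ we have the identity $\{a,a'\}=\{a+a',-aa'\}$. Also $\{\delta,N\}=0$ and $\theta\cup(-u)=0$. If $T\neq0$, these give $\{\delta,u\}=\theta\cup(\delta N)$. If $T=0$, both sides of this equation are zero. Thus the unit $u_1=(1-4b)u$ satisfies
\[
\{\delta,u_1\}=\theta\cup(N)\quad\text{in }H^2(F_v,\Z/2\Z).
\]
Choose $i$ such that $v(t_i)$ has odd coefficient in $v(N)$. By Lemma \ref{LOCAL}, replacing $t_i$ by $u_1t_i$ changes $\{\delta,t_1,\dots,t_n\}$ by the nonzero element of $H^{n+1}(F_v,\Z/2\Z)$. So one of these two choices of $t_i$ gives a nonzero class. Approximating $u_1$ by a unit of $A$ finishes the proof.
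\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{MAIN}}]
The groups $H^1(F,\Z/m\Z)$, $F^\times/F^{\times m}$ and $H^{n+1}(F,\mu_m^{\otimes n})$ decompose into their primary parts, compatibly with cup products. So we may assume that $m$ is a power of $\ell$. If $\Supp$ is empty, all $\zeta_j$ vanish by Corollary \ref{HASSE}. Otherwise take $\Y$, $\mathcal S$, $\chi$ and $t_1,\dots,t_n$ as in Propositions \ref{MODEL} and \ref{CHARACTER}. Put
\[
f_i=-t_i/t_n\quad(1\leq i\leq d),\qquad
\alpha=\chi\cup\{f_1,\dots,f_d\},\qquad
\omega=\chi\cup\{t_1,\dots,t_n\}.
\]
The relation $\{a,-a\}=0$ gives $\alpha\cup(t_n)=\omega$ and $\alpha\cup(t_i/t_n)=0$. Hence
\begin{equation}\label{ALL-SLOTS}
\alpha\cup(t_i)=\omega\qquad(1\leq i\leq n).
\end{equation}

For $y\in\mathcal S$, choose integers $c_{j,y}$ such that $\zeta_j-c_{j,y}\omega$ vanishes at $v_y$. This class is defined on $\cO_{\Y,y}[1/t_1\cdots t_n]$. By Lemma \ref{REGULAR}, it vanishes at every full valuation centered at $y$. Blow up the points of $\mathcal S$, let $E_y$ be the exceptional divisors, and put $\Phi_j=\sum_yc_{j,y}E_y$.

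We check the hypothesis of Theorem \ref{LGP} for $\alpha$, $\zeta_j$ and $\Phi_j$. Both classes vanish over all real closures. Let $v$ be a full valuation. If its center on $\Y$ is not in $\mathcal S$, then $\zeta_j$ vanishes at $v$, and we take $g_v=1$. If its center is $y\in\mathcal S$, choose $i$ with $v(t_i)$ minimal. Then $g_v=t_i^{c_{j,y}}$ is a local equation of $\Phi_j$ at the center of $v$ on the blow-up. By \eqref{ALL-SLOTS}, we have $\alpha\cup(g_v)=c_{j,y}\omega=\zeta_j$ over $F_v$.

Theorem \ref{LGP} now gives $g_j\in F^\times$ with $\zeta_j=\alpha\cup(g_j)$.
\end{proof}

In characteristic $p$, define $H^i(F,\Z/m\Z(j))$ for arbitrary $m$ by using logarithmic de Rham--Witt sheaves for the $p$-primary part, as in \cite{Ka86}. A standard argument handles that part.

\begin{corollary}\label{ALL-M}
Let $F$ be as in Theorem \ref{MAIN} and not formally real. For every $m\geq1$, every element of $H^{d+2}(F,\Z/m\Z(d+1))$ is a symbol.
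\end{corollary}

\begin{proof}
By Theorem \ref{MAIN} and primary decomposition, we may assume that $m=p^a$ with $p=\Char F$. The field $F$ has a $p$-basis $b_1,\dots,b_n$. The group $H^{n+1}(F,\Z/p\Z(n))$ is a quotient of $\Omega^n_F=F\cdot d\log b_1\wedge\dots\wedge d\log b_n$. So all its elements have the form $\chi\cup\{b_1,\dots,b_n\}$. Characters of $F$ lift from $\Z/p\Z$ to $\Z/p^a\Z$, and the same statement modulo $p^a$ follows by induction on $a$.
\end{proof}

\end{document}
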